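\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Riemann-Hilbert problems with birational monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Riemann-Hilbert problems on an arbitrary Riemann surface whose jumps are birational transformations of rationally connected varieties, and prove that they always have solutions. In particular, every representation of a Fuchsian group in a Cremona group admits an equivariant holomorphic map to projective space. We also extend the theorem of Graber, Harris and Starr to locally Moishezon families whose total space need not be K\"ahler.
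\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with Riemann-Hilbert problems in which the jump matrices are replaced by birational transformations. The simplest form of the question is as follows. A group $\Gamma$ acts faithfully and properly discontinuously on a Riemann surface $S$, and acts birationally on a projective variety $V$ through a homomorphism $\rho$. Is there a holomorphic map $w\colon S\to V$ satisfying
\begin{equation}\label{equiv}
w(\gamma z)=\rho(\gamma)\big(w(z)\big),\qquad \gamma\in\Gamma\,?
\end{equation}
We show that when $V$ is rationally connected the answer is always yes (Theorem \ref{fuchs}). The quotient $S/\Gamma$ may be compact, the group may have torsion, and nothing is assumed about $\rho$. This is a special case of our main result, which solves every Riemann-Hilbert problem with birational jumps and rationally connected fibres (Theorem \ref{main}).

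When $\rho$ is linear the solutions are the zeta-Fuchsian functions of Poincar\'e \cite{P1}, and their existence in general is part of the theory of vector bundles on Riemann surfaces \cite{Ro}. The non-linear question goes back to Poincar\'e \cite{P2} and Picard \cite{Pi}, who dealt with a single transformation. Picard's functions correspond to a lattice $\Gamma\subset\bC$ with one generator acting trivially. Both constructions start from a fixed point of the transformation, and a general representation has no fixed point. As far as we know, the problem for cocompact Fuchsian groups has remained open even when $V=\bP^2$.

Geometrically, a solution of \eqref{equiv} is a section of a family of varieties over $S/\Gamma$. Graber, Harris and Starr \cite{GHS} proved that a projective family of rationally connected varieties over a curve has a section. Their argument takes a multisection and degenerates it in a compact space of stable maps, and both steps use a polarisation. For the families arising from \eqref{equiv} the monodromy usually preserves no polarisation, and it is not clear in advance that there is any multisection. One is therefore led to ask whether the theorem of \cite{GHS} needs a K\"ahler total space. We show that it needs no global hypothesis at all: a proper holomorphic map to a Riemann surface, with rationally connected projective general fibre, has a section as soon as it has local sections (Theorem \ref{proper}).

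These results are deduced from an Oka principle which is valid over compact Riemann surfaces (Theorem \ref{oka}). We make a continuous section holomorphic near the edges of a fine triangulation, and choose an unrelated holomorphic section inside each face. We then join the two by a family of rational curves, evaluating the curve over the point $z$ at the parameter $z^k$. The error is exponentially small in $k$, and can be removed by iteration.

The idea of attaching many rational curves to a section is due to Koll\'ar, Miyaoka and Mori \cite{KMM}. Roth and Starr \cite{RS} related approximation of sections to joining them by rational curves. Gournay \cite{Go}, following Donaldson \cite{Do}, grafted spheres to obtain a Runge theorem for maps to a fixed compact almost complex manifold satisfying certain hypotheses on its spheres. His theorem is the closest precedent for Theorem \ref{oka}; see also \cite{AF,BW,CW}. The substitution $z\mapsto z^k$ is borrowed from the theory of analytic discs \cite{FG,Po}.

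Two things are not done here. Our solutions are far from unique, and we do not control their growth at the ends of a non-compact surface. We also do not know whether local sections must exist at a singular fibre near which the family is not Moishezon (Remark \ref{open}). This second question does not arise for Riemann-Hilbert problems.

\subsection*{Plan of the paper}

Section \ref{defs} fixes terminology, and Section \ref{summary} states the results. The gluing construction is carried out in Section \ref{gluing}, and the Oka principle is deduced from it in Section \ref{okaproof}. Section \ref{rc} treats rationally connected families, and Section \ref{solution} solves the Riemann-Hilbert problem. In Section \ref{examples} we specialise to algebraic families and to twistor spaces. Appendix \ref{app} collects three standard analytic tools.

\section{Families and cocycles: initial definitions}\label{defs}

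This section introduces the objects whose sections we want to construct, and recalls the facts about rational curves that we shall use.

\subsection{Conventions}

The Riemann surfaces $C$ and $S$ are connected, and may or may not be compact. Complex manifolds are Hausdorff, second countable and of pure dimension. We fix a complete metric on each, to measure uniform approximation. Discrete subsets are always closed.

Let $f\colon X\to C$ be a holomorphic map from a complex manifold of dimension $n+1$. We write $X_z$ for the fibre over $z$, and $X|_U=f^{-1}(U)$. A section \emph{near} a subset of $C$ is a section over an open neighbourhood of it. Note that $f$ is a submersion along any holomorphic section. The open unit ball in $\bC^n$ is denoted $B$.

Triangulations are smooth and locally finite, and their faces are closed. The \emph{skeleton} is the union of the edges. A triangulation can be chosen so that each face lies in a member of a given open cover, and so that the skeleton avoids a given discrete set.

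Meromorphic maps are understood in the sense of Remmert. If $g$ is meromorphic, and $s$ is a holomorphic map from a connected Riemann surface whose image is not contained in the indeterminacy locus of $g$, then $g\circ s$ extends to a holomorphic map. We use this without further comment.

\subsection{Rational curves}

A smooth projective variety $V$ is rationally connected if two general points lie on a rational curve. This property is a birational invariant. We need the following three facts about such varieties.
\begin{itemize}
\item[(F1)] Every point of $V$ lies in the image of a map $\phi\colon\bP^1\to V$ with $\phi^*T_V$ ample \cite{KMM}, \cite[Section IV.3]{Ko}.
\item[(F2)] The manifold $V$ is simply connected \cite{Ca,KMM}.
\item[(F3)] A smooth, projective, geometrically rationally connected variety over $\bC((t))$ has a rational point. This follows from \cite{GHS}; see \cite[Section 7]{CT}.
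\end{itemize}

\begin{defn}
Let $f\colon X\to C$ be holomorphic. A point $x\in X$ is \emph{very free} if it lies in the image of a holomorphic map $\phi\colon \bP^1\to X_{f(x)}$, along which $f$ is a submersion, such that
\[\phi^*T_{X/C}\cong\cO(a_1)\oplus\cdots\oplus\cO(a_n),\qquad a_i\geq 1.\]
\end{defn}

\subsection{Rationally connected families}

\begin{defn}
A \emph{rationally connected family} is a proper holomorphic map $f\colon X\to C$ from a connected complex manifold which, outside a discrete subset of $C$, is a submersion with rationally connected projective fibres. The remaining fibres are called \emph{bad}.
\end{defn}

Such a family is \emph{locally projective} if each point of $C$ has a neighbourhood $U$ such that $X|_U$ embeds in some $\bP^N\times U$ over $U$. It is \emph{locally Moishezon} if $X|_U$ is only required to be bimeromorphic over $U$ to a family which embeds in this way. Neither condition says anything about the global geometry of $X$.

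\subsection{Birational cocycles}

The jumps of a Riemann-Hilbert problem will be specified as follows.

\begin{defn}
A \emph{birational cocycle} on $C$ consists of
\begin{itemize}
\item[(a)] a locally finite cover of $C$ by non-empty connected open sets $U_i$;
\item[(b)] locally projective, rationally connected families $f_i\colon X_i\to U_i$;
\item[(c)] bimeromorphic maps $g_{ij}\colon X_j|_{U_{ij}}\dashrightarrow X_i|_{U_{ij}}$ over $U_{ij}=U_i\cap U_j$,
\end{itemize}
such that $g_{ii}=\operatorname{id}$, and $g_{ij}\circ g_{jk}=g_{ik}$ over triple intersections.
\end{defn}

We write $X_{ij}^\circ\subset X_j|_{U_{ij}}$ for the set of points at which $g_{ij}$ is a local isomorphism. Its complement is a nowhere dense analytic subset, and $g_{ij}$ maps it isomorphically onto $X_{ji}^\circ$. Since $g_{ij}$ need not be an isomorphism on any fibre, the $X_i$ do not in general glue to give a proper family.

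\subsection{Two basic examples}\label{basic}

Take $C=\bP^1$, covered by $U_+=\{|z|<2\}$ and $U_-=\{|z|>1/2\}$, and put $X_\pm=U_\pm\times V$. A birational cocycle is then a birational transformation $g(z)$ of $V$ depending meromorphically on a point of the annulus $U_+\cap U_-$. The corresponding problem is to find maps $w_\pm\colon U_\pm\to V$ with $w_+(z)=g(z)(w_-(z))$.

For the second example let $C$ be compact, let $V$ be a rational surface, and take a homomorphism $\rho\colon\pi_1(C)\to\Aut(V)$. The associated flat bundle $X\to C$ is a locally projective, rationally connected family. Suppose that the image of $\rho$ contains an automorphism $g$ of positive entropy (see \cite{Mc} for examples). Then $X$ is not bimeromorphic to a K\"ahler manifold. Indeed, the class of a K\"ahler current on $X$ would restrict to a big class $\alpha$ on $V$ with $g^*\alpha=\alpha$. There is a nonzero nef class $\theta$ with $g^*\theta=\lambda\theta$ and $\lambda>1$. Invariance of the intersection form gives $\alpha\cdot\theta=0$, which is impossible. Thus even this case lies outside the scope of \cite{GHS}.

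\section{Summary of the results}\label{summary}

Here we state the main theorems, beginning with the Riemann-Hilbert problem and ending with the general principle from which everything is deduced.

\subsection{The Riemann-Hilbert problem}

Fix a birational cocycle on $C$ and a discrete, possibly empty, subset $\Sigma\subset C$. For each $p\in\Sigma$ fix an index $i(p)$ with $p\in U_{i(p)}$, a germ $\sigma_p$ at $p$ of a holomorphic section of $X_{i(p)}$, and an integer $m_p\geq 0$.

\begin{problem}\label{rh}
Find holomorphic sections $s_i\colon U_i\to X_i$ with the following two properties.
\begin{itemize}
\item[(RH1)] \emph{Jumps.} For all $z\in U_{ij}$ outside a discrete subset of $U_{ij}$,
\[s_j(z)\in X_{ij}^\circ\qquad\text{and}\qquad s_i(z)=g_{ij}(s_j(z)).\]
\item[(RH2)] \emph{Normalisation.} For each $p\in\Sigma$ the sections $s_{i(p)}$ and $\sigma_p$ have the same $m_p$-jet at $p$.
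\end{itemize}
\end{problem}

\begin{thm}\label{main}
Problem \ref{rh} always has a solution.
\end{thm}

\subsection{Equivariant maps}

Let $\Gamma$ act faithfully and properly discontinuously on a Riemann surface $S$ by holomorphic automorphisms, and let $\rho\colon\Gamma\to\Bir(V)$ be a homomorphism. We call a holomorphic map $w\colon S\to V$ \emph{equivariant} if, for each $\gamma\in\Gamma$ and all $z$ outside a discrete set depending on $\gamma$, the map $\rho(\gamma)$ is a local isomorphism at $w(z)$ and \eqref{equiv} holds.

\begin{thm}\label{fuchs}
Let $V$ be a smooth, projective, rationally connected variety. Then every homomorphism $\rho\colon\Gamma\to\Bir(V)$ admits an equivariant holomorphic map $w\colon S\to V$. Moreover, one can prescribe arbitrary finite jets of $w$ at finitely many points having trivial stabilisers and lying in distinct orbits.
\end{thm}

The class of varieties here cannot be enlarged. Indeed, for $S=\bP^1$ and $\Gamma$ trivial, the conclusion implies that any two points of $V$ lie on a rational curve.

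\subsection{Sections of proper maps}

For families with a genuine total space we have a local-to-global principle, in which the bad fibres are arbitrary.

\begin{thm}\label{proper}
A rationally connected family $f\colon X\to C$ has a holomorphic section if and only if every fibre has a component of multiplicity one.

Suppose that this holds. Let $u$ be a holomorphic section near a compact set $K\subset C$. At each point $p$ of a discrete set $\Sigma\subset C$ fix an integer $m_p\geq0$ and a germ $\sigma_p$ of a holomorphic section, equal to the germ of $u$ if $p\in K$. Then $u$ is a uniform limit on $K$ of global holomorphic sections having the same $m_p$-jet as $\sigma_p$ at every $p\in\Sigma$.
\end{thm}

\begin{cor}\label{ghs}
Every locally Moishezon, rationally connected family over a Riemann surface has a holomorphic section, and satisfies the conclusion of Theorem \ref{proper}.
\end{cor}

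\subsection{An Oka principle}

In the following statement $f$ need not be proper, and its fibres need not be algebraic. The case $L=C$ is allowed when $C$ is compact.

\begin{thm}\label{oka}
Let $f\colon X\to C$ be holomorphic, and let $K\subset L\subset C$ be compact. Let $u$ be a continuous section near $L$ which is holomorphic near $K$. Suppose that for each $z\in L$, either $u$ is holomorphic near $z$, or $u(z)$ is a very free point.

Then $u$ is a uniform limit on $K$ of sections holomorphic near $L$. These can be chosen to agree with $u$ to any given finite order on a given finite subset of $K$. If $L=C$, they can also be chosen homotopic to $u$ over the skeleton of a triangulation.
\end{thm}

\section{Gluing across a circle}\label{gluing}

In this section we show how to pass from one holomorphic section to another nearby one across a circle, changing each of them by an arbitrarily small amount away from that circle.

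\subsection{The model case}

For $|a|,|b|<1/2$ the formula
\[\Phi(a,b,\zeta)=\frac{a+\zeta+b\,\zeta^2}{1+\zeta^2}\]
defines a holomorphic family of maps $\bP^1\to\bP^1$ sending $0$ to $a$ and $\infty$ to $b$. Let $a(z)$ and $b(z)$ be small holomorphic functions near the unit circle. As $k\to\infty$, the meromorphic function $\Phi(a(z),b(z),z^k)$ converges exponentially fast to $a(z)$ inside the circle and to $b(z)$ outside it. It becomes complicated only in a thin layer around the circle, and there it is exactly holomorphic as a map to $\bP^1$. No estimate in that layer will be needed.

\subsection{Joining nearby points}

We first find a substitute for $\Phi$ on a general manifold.

\begin{defn}
A \emph{linked chart} for $f\colon X\to C$ is an open subset $N\subset X$, together with an isomorphism $\chi\colon f(N)\times B\to N$ over $C$ and a holomorphic map over $C$
\[\Phi\colon (N\times_C N)\times\bP^1\to X,\qquad \Phi(x,y,0)=x,\quad \Phi(x,y,\infty)=y.\]
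\end{defn}

\begin{lemma}\label{link}
Every very free point lies in a linked chart.
\end{lemma}

\begin{proof}
We may replace $X$ by the open set on which $f$ is a submersion. Let $\phi$ be a curve through the very free point $x$, as in the definition. Composing with a map $\bP^1\to\bP^1$ of degree two, we can assume that $\phi(0)=\phi(\infty)=x$. Put $E=\phi^*T_{X/C}$. Then $H^1(E)=H^1(E(-2))=0$, and there is an exact sequence
\[0\to E\to\phi^*T_X\to\cO\to 0.\]

The graph of $\phi$ in $\bP^1\times X$ has normal bundle $\phi^*T_X$, whose first cohomology vanishes. By Kodaira's theorem \cite{Kod}, it moves in a family of submanifolds parameterised by a complex manifold $M$ with tangent space $H^0(\phi^*T_X)$. After shrinking $M$ these are all graphs of maps $\bP^1\to X$. Each such map lies in a fibre, since its composite with $f$ takes values in a small disc.

Evaluation at $0$ and $\infty$ therefore defines a map $M\to X\times_C X$. It is a submersion at $\phi$: the vanishing of $H^1(E)$ shows that $H^0(\phi^*T_X)\to T_{f(x)}C$ is onto, and the vanishing of $H^1(E(-2))$ shows that its kernel $H^0(E)$ maps onto $E_0\oplus E_\infty$. A local section of this submersion near $(x,x)$ gives $\Phi$, and we take $N$ to be a small product neighbourhood of $x$.
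\end{proof}

\subsection{The general case}

Let $Y\subset C$ be compact and fix $R>1$. Suppose that $Y$ contains disjoint closed discs $D_1,\dots,D_l$, with $l\geq1$, each of the form $\{|z|\leq R\}$ for a holomorphic co-ordinate $z$ defined near it. We use the same letter for all these co-ordinates, so that an inequality in $z$ defines a subset with one piece in each disc. Put
\[Z=Y\setminus\{|z|<1/R\},\qquad Y^+=Y\setminus(D_1\cup\dots\cup D_l).\]

\begin{prop}\label{glue}
Let $s$ be a holomorphic section near $Z$. Suppose that for each $j$ there is a linked chart $N_j$ with $D_j\subset f(N_j)$ and $s(D_j\cap Z)\subset N_j$. Fix a finite set $\Sigma\subset Y^+$ and an integer $m\geq 0$. Then there are sections $s_k$, holomorphic near $Y$, which converge uniformly to $s$ on $Y^+$ and have the same $m$-jets as $s$ on $\Sigma$.
\end{prop}

\begin{proof}
Choose open sets $Z\subset W'\Subset W''\neq C$ with $s$ holomorphic on $W''$. Lemma \ref{coords} gives an open embedding $\psi\colon W'\times B\to X$ over $C$ with $\psi(\,\cdot\,,0)=s$. Fix $1<r<R$ and put
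\[\Delta=\{|z|<1/r\},\qquad A=\{1/R<|z|<R\},\qquad W=W'\setminus\{|z|\leq r\}.\]
These three open sets cover $Y$, and their only overlaps are
\[A^-=A\cap\Delta=\{1/R<|z|<1/r\},\qquad A^+=A\cap W=\{r<|z|<R\}.\]

\smallskip\noindent\emph{The matching equations.}
Over $D_j$ let $\chi$ and $\Phi$ be the maps belonging to $N_j$. Choose $0<\delta<1$ so that $\psi(z,b)\in N_j$ whenever $z\in\bar A\cap D_j$ and $|b|\leq\delta$. The map
\[\Psi(z,a,b,\zeta)=\Phi\big(\chi(z,a),\psi(z,b),\zeta\big)\]
is then holomorphic near the compact set given by $z\in\bar A$, $|a|,|b|\leq\delta$ and $\zeta\in\bP^1$. It equals $\chi(z,a)$ at $\zeta=0$ and $\psi(z,b)$ at $\zeta=\infty$. By compactness there is an $\eta>0$ such that for $|\zeta|\leq\eta$ we can write
\begin{equation}\label{PQ}
\begin{aligned}
\Psi(z,a,b,\zeta)&=\chi\big(z,\,a+\zeta P(z,a,b,\zeta)\big),\\
\Psi(z,a,b,\zeta^{-1})&=\psi\big(z,\,b+\zeta Q(z,a,b,\zeta)\big),
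\end{aligned}
\end{equation}
with $P$ and $Q$ holomorphic and $\bC^n$-valued. Let $M$ bound $P$ and $Q$, and their Lipschitz constants in $(a,b)$, on this compact set.

Write $H^\infty(U)$ for the Banach space of bounded holomorphic maps $U\to\bC^n$, and give direct sums the maximum norm. Let $\cE$ be the space of quadruples
\[e=(x,a,b,y)\in H^\infty(\Delta)\oplus H^\infty(A)\oplus H^\infty(A)\oplus H^\infty(W)\]
in which the $m$-jet of $y$ vanishes on $\Sigma$. Suppose that $\|e\|\leq\delta$ and $r^{-k}\leq\eta$, and consider the three holomorphic sections
\begin{equation}\label{three}
\chi(z,x(z))\ \text{ on }\Delta,\qquad \Psi(z,a(z),b(z),z^k)\ \text{ on }A,\qquad \psi(\,\cdot\,,y)\ \text{ on }W.
\end{equation}
By \eqref{PQ} they agree on the overlaps precisely when
\begin{equation}\label{match}
x-a=z^kP(z,a,b,z^k)\ \text{ on }A^-,\qquad y-b=z^{-k}Q(z,a,b,z^{-k})\ \text{ on }A^+.
\end{equation}
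We write this as $Te=H_k(e)$, where
\[T\colon\cE\to\cF=H^\infty(A^-)\oplus H^\infty(A^+),\qquad T(x,a,b,y)=(x-a,\,y-b).\]
The operator $T$ is independent of $k$. On the ball $\|e\|\leq\delta$, both the norm and the Lipschitz constant of $H_k$ are at most $Mr^{-k}$.

\smallskip\noindent\emph{The operator $T$ is surjective.}
On $A^-$ this is the Laurent decomposition: a bounded holomorphic function there is the sum of one which is bounded and holomorphic for $|z|<1/r$, and one which is bounded and holomorphic for $|z|>1/R$.

Now take $g\in H^\infty(A^+)$. Choose $r<r_1<r_2<R$, and a smooth function $\kappa$ equal to $1$ for $|z|\leq r_1$ and to $0$ for $|z|\geq r_2$. Then $\kappa g$ extends by zero to $W$, and $(\kappa-1)g$ extends by zero to $A$. The form $g\,\bar\partial\kappa$ is smooth and compactly supported in $W''$. Since $W''\neq C$, its components are open Riemann surfaces, so we can solve $\bar\partial h=g\,\bar\partial\kappa$ on $W''$. The function $h$ is holomorphic near $\Sigma$, and after subtracting a holomorphic function on $W''$ we can assume that its $m$-jet vanishes there. It is bounded on $W'$. The functions
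\[y=\kappa g-h,\qquad b=(\kappa-1)g-h\]
are bounded and holomorphic on $W$ and $A$ respectively. They satisfy $y-b=g$ on $A^+$, and the $m$-jet of $y$ vanishes on $\Sigma$.

\smallskip\noindent\emph{Conclusion.}
For large $k$, Lemma \ref{iterate} gives a solution of \eqref{match} with $\|e\|=O(r^{-k})$. The sections \eqref{three} then define a holomorphic section $s_k$ near $Y$. On $Y^+\subset W$ it equals $\psi(\,\cdot\,,y)$, and so has the required properties.
\end{proof}

\section{From continuous to holomorphic sections}\label{okaproof}

We now prove Theorem \ref{oka}. The point is that, for a fine enough triangulation, the only jumps left by Mergelyan's theorem are of the kind removed in the last section.

\subsection{Approximation along the skeleton}

Replace $X$ by the open set on which $f$ is a submersion. This set contains $u(L)$ and the curves defining the very free points, so after shrinking the domain of $u$ the hypotheses are unchanged. Let $U\supset K$ be the open set on which $u$ is holomorphic.

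By Lemma \ref{link} the surface $C$ is covered by $U$, by $C\setminus L$, and by the open sets $u^{-1}(N)\setminus K$, where $N$ runs over the linked charts. Choose a triangulation subordinate to this cover, and let $Y$ be the union of the finitely many faces meeting $L$. Call a face $F\subset Y$ a \emph{hole} if it is not contained in $U$. A hole is disjoint from $K$, and $u(F)$ lies in a linked chart $N_F$.

If there are no holes then $u$ is already holomorphic near $L$. Otherwise, let $Y'\neq C$ be obtained from $Y$ by deleting the interiors of the holes. Proposition \ref{mergelyan} gives a section $s$, holomorphic near $Y'$, which is as close as we like to $u$ on $Y'$ and has the required jets. In particular we can assume that $s(\partial F)\subset N_F$ for every hole $F$.

\subsection{Filling the holes}

For each hole choose a Riemann map from its interior to the unit disc, and let $z$ be $R^2$ times this map. As $R$ decreases to $1$, the region $\{1/R\leq|z|<R^2\}$ enters any given neighbourhood of $\partial F$. So for $R$ close to $1$, the section $s$ is defined on this region and maps it into $N_F$. We also have $F\subset f(N_F)$.

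Proposition \ref{glue} therefore applies to $Y$ and the discs $\{|z|\leq R\}$. It gives sections holomorphic near $Y\supset L$, with the required jets, converging uniformly to $s$ on $Y'$. The set $Y'$ contains $K$ and all the edges of $Y$. Since sufficiently close sections of a submersion are homotopic, this proves Theorem \ref{oka}. \qed

\section{Rationally connected fibres}\label{rc}

When the fibres are rationally connected and projective, there is no topological obstruction to finding the continuous section required by Theorem \ref{oka}. We prove this in a form which will also apply to birational cocycles.

\subsection{Global sections}

\begin{prop}\label{global}
Let $f\colon X\to C$ be holomorphic. Fix a triangulation of $C$ with skeleton $G$, and a discrete set $\Sigma\subset C\setminus G$. Assume that
\begin{itemize}
\item[(a)] the fibres over $G$ are non-empty and connected, and $f$ is a submersion along them;
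\item[(b)] over $C\setminus(G\cup\Sigma)$ the map $f$ is a proper submersion with rationally connected projective fibres.
\end{itemize}
Suppose given a germ $\sigma_p$ of a holomorphic section and an integer $m_p\geq0$ for each $p\in\Sigma$. Let $Y_0$ be a finite, possibly empty, union of faces, and let $s_0$ be a holomorphic section near $Y_0$ with germ $\sigma_p$ at each $p\in\Sigma\cap Y_0$. Then $s_0$ is a uniform limit on $Y_0$ of global holomorphic sections having the same $m_p$-jet as $\sigma_p$ at every $p\in\Sigma$.
\end{prop}

\begin{proof}
Fix $\epsilon>0$. List the remaining faces as $F_1,F_2,\dots$, and put $Y_k=Y_{k-1}\cup F_k$. We construct sections $s_k$, holomorphic near $Y_k$, which have the correct jets on $\Sigma\cap Y_k$ and lie within $2^{-k}\epsilon$ of $s_{k-1}$ on $Y_{k-1}$.

A submersion over an interval with non-empty connected fibres has a continuous section with prescribed germs at the ends. So by (a) we can extend $s_{k-1}$ continuously over $\partial F_k$, without changing it near $Y_{k-1}$. By Proposition \ref{mergelyan} we can approximate the result by a section $u$ which is holomorphic near $Y_{k-1}\cup\partial F_k$ and has the same jets on $\Sigma\cap Y_{k-1}$. After shrinking its domain, we also set $u=\sigma_p$ near each of the finitely many points $p\in\Sigma\cap F_k$.

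Choose a compact surface with boundary $D$ in the interior of $F_k$, disjoint from $\Sigma$, such that $u$ is defined near the closure of $F_k\setminus D$. By (b), Ehresmann's theorem and (F2), the map $f$ is a fibre bundle over $D$ with simply connected fibre. Hence $u|_{\partial D}$ extends to a continuous section over $D$, and we use this extension to redefine $u$ on $D$.

The section $u$ is now continuous near $Y_k$ and holomorphic outside $D$. Its values over $D$ are very free by (F1). Theorem \ref{oka}, with $K=Y_{k-1}\cup(\Sigma\cap F_k)$ and $L=Y_k$, gives $s_k$.

If $C$ is compact the process terminates. Otherwise, since the metric on $X$ is complete, the $s_k$ converge locally uniformly to a holomorphic section. In both cases the result has the correct jets and lies within $\epsilon$ of $s_0$ on $Y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proper}]
A fibre $X_p$ has a component of multiplicity one precisely when $f$ is a submersion at some point of it, that is, when there is a germ of a holomorphic section at $p$. The condition is therefore necessary.

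Assume that it holds. Enlarge $\Sigma$ to contain the points with bad fibres, and choose a germ $\sigma_p$ at each new point, using $u$ when $p\in K$. Let $U$ be a neighbourhood of $K$ on which $u$ is defined, with $U\cap\Sigma\subset K$. Take a triangulation subordinate to $\{U,\,C\setminus K\}$ whose skeleton avoids $\Sigma$, and let $Y_0$ be the union of the faces meeting $K$. Now apply Proposition \ref{global}. The case $K=\emptyset$ gives the existence of a section.
\end{proof}

\subsection{Local sections}

Corollary \ref{ghs} follows from Theorem \ref{proper} and the next lemma.

\begin{lemma}\label{local}
A locally Moishezon, rationally connected family has a germ of a holomorphic section at every point of the base.
\end{lemma}

\begin{proof}
Suppose first that $X\subset\bP^N\times U$, where $U$ is a disc with co-ordinate $t$ centred at the given point. By the relative form of Chow's theorem, after shrinking $U$ the family is cut out by finitely many homogeneous polynomials with coefficients in $\cO(U)$. These coefficients generate a countable $\bQ$-algebra $\Lambda$, so evaluation at $t_0$ embeds $\Lambda$ in $\bC$ for all but countably many $t_0\in U$.

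The equations define a projective scheme over the fraction field of $\Lambda$, whose base change along such an embedding is $X_{t_0}$. This scheme is therefore smooth and geometrically rationally connected. By (F3) the equations have a nonzero solution over $\bC((t))$. Rescaling it gives a solution over $\bC[[t]]$ with one co-ordinate equal to $1$. Artin's approximation theorem \cite{Ar} then gives a convergent solution.

In general, resolution of singularities shows that the family is locally bimeromorphic to one of the kind just considered. Since the projection is a submersion along a local section of that model, we can move the section so that it does not lie in the indeterminacy locus. Its image is a local section of $f$.
\end{proof}

As in the projective case, one consequence is that rational curves lift.

\begin{cor}
Let $f\colon X\to Y$ be a locally projective map of connected complex manifolds, which is a submersion with rationally connected fibres over the complement $Y^\circ$ of a proper analytic subset. Every holomorphic map $h\colon C\to Y$ whose image meets $Y^\circ$ lifts to $X$, with prescribed values at finitely many points of $h^{-1}(Y^\circ)$. In particular, if two general points of $Y$ lie on a rational curve, the same is true of $X$.
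\end{cor}

\begin{proof}
Take the component of $C\times_YX$ which dominates $C$, and resolve its singularities by blow-ups which are isomorphisms over $h^{-1}(Y^\circ)$. The result is a locally projective, rationally connected family, and Corollary \ref{ghs} applies.
\end{proof}

\begin{remark}\label{open}
There are rationally connected families which are not locally Moishezon, such as those arising from Looijenga's smoothings of singular Inoue surfaces \cite{Lo}. Theorem \ref{proper} applies to them, but we do not know whether its condition on multiplicities is automatic in general.
\end{remark}

\section{Solution of the Riemann-Hilbert problem}\label{solution}

In this section we prove Theorems \ref{main} and \ref{fuchs}. Although a birational cocycle has no proper total space in general, it has one which fails to be proper only over a graph, and Proposition \ref{global} allows for this.

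\subsection{A total space}

Take the data of Problem \ref{rh}. Shrink the cover to an open cover $(U_i')$ with $\overline{U_i'}\subset U_i$, keeping $p\in U'_{i(p)}$ for each $p\in\Sigma$.

A fibre of $X_j|_{U_{ij}}$ which is disjoint from $X_{ij}^\circ$ is a union of irreducible components of the complement of $X_{ij}^\circ$. Since $f_j$ is proper, such fibres lie over a discrete subset of $U_{ij}$. Let $\Sigma'$ be the set of points which, for some $i$ and $j$, lie in $\overline{U_i'}\cap\overline{U_j'}$ and have a fibre in $X_j$ which is either bad or disjoint from $X_{ij}^\circ$. Then $\Sigma'$ is discrete in $C$.

Choose a triangulation whose skeleton $G$ avoids $\Sigma\cup\Sigma'$, subordinate to the cover by the open sets
\[U_i'\setminus\{p\in\Sigma: i(p)\neq i\}.\]
Each face $F$ thus receives an index $i(F)$ with $F\subset U'_{i(F)}$, and $i(F)=i(p)$ whenever $p\in F\cap\Sigma$. For $z\in C$ put
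\[I(z)=\{i(F): z\in F\}.\]
Note that $I(z')\subset I(z)$ for all $z'$ near $z$.

Define $X$ to be the set of pairs consisting of a point $z\in C$ and a tuple $(x_i)_{i\in I(z)}$, with $x_i\in f_i^{-1}(z)$, such that
\[x_j\in X_{ij}^\circ,\qquad x_i=g_{ij}(x_j)\qquad\text{for all }i,j\in I(z).\]
Let $f\colon X\to C$ be the projection.

\begin{lemma}\label{total}
The set $X$ is naturally a complex manifold, and $f$ is holomorphic. Over the interior of a face $F$ it coincides with $X_{i(F)}$. Conditions (a) and (b) of Proposition \ref{global} hold for the discrete set $\Sigma\cup\Sigma'$.
\end{lemma}

\begin{proof}
Given a point $(z,(x_i))\in X$, the maps $g_{ij}$ identify small neighbourhoods of the points $x_i\in X_i$ with each other. Since $I(z')\subset I(z)$ for nearby $z'$, this common neighbourhood maps injectively to $X$. We take these injections as charts. Their overlaps are open, and the transition functions are restrictions of the $g_{ij}$. Countably many of them cover $X$.

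To check that $X$ is Hausdorff it is enough to separate two distinct points over the same $z$. As $g_{ij}$ is injective on $X_{ij}^\circ$, the two tuples differ in every entry. Their neighbourhoods can therefore be chosen disjoint in every $X_i$ with $i\in I(z)$, and the resulting charts are disjoint.

The description over the interior of a face is immediate, and gives (b). For $z\in G$ and any $j\in I(z)$, the cocycle condition identifies $X_z$ with
\[f_j^{-1}(z)\cap\bigcap_{i\in I(z)}X_{ij}^\circ.\]
Since $z\notin\Sigma'$, this is a non-empty Zariski open subset of a connected projective manifold along which $f_j$ is a submersion. This gives (a).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For each $i$, the maps $g_{ij}$ on the charts of $X$ combine to give a meromorphic map
\[g_i\colon X|_{U_i}\dashrightarrow X_i.\]
The set $E_i\subset X|_{U_i}$ where $g_i$ is not a local isomorphism is analytic and nowhere dense. We can therefore choose distinct points $p_i\in U_i\setminus(G\cup\Sigma\cup\Sigma')$, and at each $p_i$ a germ of a section of $f$ through a point outside $E_i$. The points $p_i$ form a discrete set because the cover is locally finite.

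At the points of $\Sigma$ we have the given germs $\sigma_p$, which are sections of $f$ because $X$ coincides with $X_{i(p)}$ near $p$. At the other points of $\Sigma'$ we choose germs using Lemma \ref{local}. By Lemma \ref{total} and Proposition \ref{global}, there is a holomorphic section $s\colon C\to X$ which has the prescribed jets on $\Sigma$ and satisfies $s(p_i)\notin E_i$ for all $i$.

Since $U_i$ is connected, $s^{-1}(E_i)$ is discrete in $U_i$, and $s_i=g_i\circ s$ extends to a holomorphic section of $X_i$. At a point $z\in U_{ij}$ outside $s^{-1}(E_i)\cup s^{-1}(E_j)$, the map $g_{ij}=g_i\circ g_j^{-1}$ is a local isomorphism taking $s_j(z)$ to $s_i(z)$. This is (RH1). Condition (RH2) holds because $g_{i(p)}$ is the identity over a neighbourhood of $p$. \qed

\subsection{Proof of Theorem \ref{fuchs}}

Let $\pi\colon S\to C=S/\Gamma$ be the quotient map. Choose a locally finite cover of $C$ by discs $U_i$, with no branch point in any overlap, and a component $\tilde U_i$ of each $\pi^{-1}(U_i)$. We can assume that $\tilde U_i$ is a disc with co-ordinate $\tau$, on which its stabiliser $\Gamma_i$ acts by rotations, and that $t=\tau^{|\Gamma_i|}$ is a co-ordinate on $U_i$. We also arrange that some $\Gamma_i$ is trivial, and that each point at which a jet is prescribed lies in some $\tilde U_i$ with $\Gamma_i$ trivial.

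The finite group $\Gamma_i$ acts birationally on $\bA^1\times V$, by rotations on the first factor and through $\rho$ on the second. Take a smooth model of the field of invariants which is projective over the $t$-line, and let $X_i\to U_i$ be its restriction. When $\Gamma_i$ is trivial we take $X_i=U_i\times V$. Since $\Gamma_i$ acts faithfully on $\tau$, the whole function field is obtained from the field of invariants by adjoining $\tau$. Thus $\tilde U_i\times V$ is bimeromorphic to the pullback of $X_i$. In particular, $X_i$ is a rationally connected family.

Translating by $\Gamma$ extends this identification to a bimeromorphic map
\[q_i\colon\pi^{-1}(U_i)\times V\dashrightarrow\pi^{-1}(U_i)\times_{U_i}X_i.\]
It intertwines the diagonal action of $\Gamma$ on the left with the action on the first factor on the right. For $i\neq j$ the map $\pi$ is unramified over $U_{ij}$, so $q_i\circ q_j^{-1}$ descends to a bimeromorphic map $g_{ij}$. These maps form a birational cocycle. Let $(s_i)$ be a solution of Problem \ref{rh} with the required jets, and let $\tilde s_i$ denote the pullback of $s_i$ to $\pi^{-1}(U_i)$.

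Let $S^*\subset S$ be the connected open set of points with trivial stabiliser. Call $z\in S^*\cap\pi^{-1}(U_i)$ \emph{good} if $q_i^{-1}$ is a local isomorphism at $\tilde s_i(z')$ for all $z'$ in a punctured neighbourhood of $z$. By (RH1) this does not depend on $i$. By the identity theorem, the good points form an open and closed subset of $S^*$. When $\Gamma_i$ is trivial, $q_i$ is the identity over $\tilde U_i$, so this subset is non-empty. Hence every point of $S^*$ is good.

The formulae $(z,w(z))=q_i^{-1}(\tilde s_i(z))$ therefore define holomorphic maps $\pi^{-1}(U_i)\to V$, which agree on overlaps by (RH1). The resulting map $w\colon S\to V$ has the prescribed jets.

Finally, fix $\gamma\in\Gamma$. For general $z\in\pi^{-1}(U_i)$, equivariance of $q_i$ expresses $\rho(\gamma)$ as the composite of $q_i$ on the fibre over $z$ with $q_i^{-1}$ on the fibre over $\gamma z$. So $\rho(\gamma)$ is a local isomorphism at $w(z)$, and takes it to $w(\gamma z)$. By the identity theorem the same holds for all $z\in S$ outside a discrete set. \qed

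\section{Two classes of examples}\label{examples}

We end with two special cases, one in which the total space is algebraic and one in which not even the fibres are.

\subsection{Algebraic families}

Suppose that $X$ and $C$ are projective. Holomorphic sections are then algebraic, and every finite jet of a formal section is the jet of a holomorphic germ, because $f$ is a submersion at its base point. Theorem \ref{proper} therefore gives weak approximation for the generic fibre at all places of $\bC(C)$.

This property was conjectured by Hassett and Tschinkel \cite{HT}, who proved it at places of good reduction; see \cite{RS,TZ} for further cases. Its refinement by uniform approximation was studied by Benoist and Wittenberg \cite{BW}. Our concern has been with families having no global algebraic structure, and we claim no priority for this specialisation. Note that the gluing in Section \ref{gluing} takes place away from the bad fibres, which is why their geometry plays no part.

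\subsection{Twistor spaces}

Let $Z$ be the twistor space of a connected anti-self-dual four-manifold \cite{AHS}. It is covered by rational curves with normal bundle $\cO(1)^{\oplus2}$, so every point of $C\times Z\to C$ is very free. Any homomorphism $\pi_1(C)\to\pi_1(Z)$ is induced by a continuous map. Theorem \ref{oka} shows that, for every compact Riemann surface $C$, it is also induced up to conjugacy by a holomorphic map.

These manifolds also show that very free curves alone do not produce sections. Let $Z$ be the twistor space of a flat torus, on which a translation of order two acts freely, and let the same group act on $\bP^1$ by $z\mapsto -z$. The quotient of $\bP^1\times Z$ is a compact complex manifold fibred over $\bP^1$, and every point of a smooth fibre is very free. But there are two double fibres, and so no holomorphic section. For such families the topological hypothesis of Theorem \ref{oka} is a real restriction.

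\appendix

\section{Analytic tools}\label{app}

We collect here the standard results used in Sections \ref{gluing} to \ref{rc}.

\subsection{Mergelyan's theorem for sections}

\begin{prop}\label{mergelyan}
Let $Y\neq C$ be a finite subcomplex of a triangulation of $C$, and let $Y_2$ be the union of its faces. Let $u$ be a continuous section of $f\colon X\to C$ over the union of $Y$ and a neighbourhood of $Y_2$. Assume that $u$ is holomorphic near $Y_2$, and that $f$ is a submersion along $u(Y)$. Then $u$ is a uniform limit on $Y$ of sections holomorphic near $Y$. These can be chosen to agree with $u$ to any given finite order on a given finite subset of $Y_2$.
\end{prop}

This is Forstneri\v c's Mergelyan theorem for sections of a holomorphic submersion \cite[Section 3.8]{Fo}. To put it in the usual form, first make a small change in $u$ so that it is holomorphic near the vertices outside $Y_2$. Then thicken these vertices and $Y_2$ slightly. The result is a compact domain with finitely many disjoint smooth arcs attached, lying in an open Riemann surface, and $u$ can be smoothed along the arcs. The neighbourhoods on which the approximating sections are defined may shrink as the approximation improves.

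\subsection{Co-ordinates along a section}

\begin{lemma}\label{coords}
Let $W'\Subset W''\neq C$ be open subsets of $C$, and let $s$ be a holomorphic section of $f\colon X\to C$ over $W''$. Then there is a holomorphic open embedding $\psi\colon W'\times B\to X$ over $C$ with $\psi(\,\cdot\,,0)=s$.
\end{lemma}

\begin{proof}
The components of $W''$ are open Riemann surfaces. Hence $W''$ is Stein and $s^*T_{X/C}$ is trivial. By Siu's theorem \cite{Si}, the submanifold $s(W'')$ has a Stein neighbourhood on which $f$ is a submersion. By Cartan's Theorem B, a frame of $s^*T_{X/C}$ extends to vertical vector fields $\xi_1,\dots,\xi_n$ on this neighbourhood. Composing their flows gives a map
\[(z,b)\mapsto\exp(b_1\xi_1)\circ\cdots\circ\exp(b_n\xi_n)\,(s(z)),\]
defined near the zero section. It lies over $C$ and is a local isomorphism along that section. By compactness it is an open embedding for $z\in W'$ and $b$ in a small ball, which we rescale to $B$.
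\end{proof}

\subsection{Perturbations of a surjective operator}

The last result is the usual iteration of Lyusternik and Graves.

\begin{lemma}\label{iterate}
Let $T\colon\cE\to\cF$ be a surjective bounded operator between Banach spaces. There is a constant $c>0$ with the following property. Let $H$ be a map from the closed ball of radius $\delta$ in $\cE$ to $\cF$, with $\|H(0)\|\leq\mu$ and Lipschitz constant at most $\mu$. If $2c\mu\leq\min(1,\delta)$, then the equation $Te=H(e)$ has a solution with $\|e\|\leq 2c\mu$.
\end{lemma}

\begin{proof}
By the open mapping theorem we can choose $c$ so that each $g\in\cF$ has a preimage of norm at most $c\|g\|$. Put $e_0=0$, and let $e_{j+1}-e_j$ be such a preimage of $H(e_j)-Te_j$. Then $Te_{j+1}=H(e_j)$, and induction gives $\|e_{j+1}-e_j\|\leq(c\mu)^{j+1}$. The sequence therefore stays in the ball of radius $2c\mu$ and converges to a solution.
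\end{proof}

\end{document}
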